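\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\DeclareMathOperator{\divergence}{div}
\newcommand{\essosc}{\operatornamewithlimits{ess\,osc}}
\newcommand{\esssup}{\operatornamewithlimits{ess\,sup}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\fl}{{\mathbf a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\,dx}
\newcommand{\dt}{\,dt}

\begin{document}

\title[Harnack's inequality under Orlicz growth]{Harnack's inequality and Aronson-type bounds\\ for parabolic equations\\ of generalized $p$-Laplacian type}
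\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider parabolic equations with measurable coefficients and Orlicz-type growth, which may alternate between degenerate and singular behavior. We prove that the intrinsic Harnack inequality holds if and only if the lower index of the growth function exceeds $2n/(n+1)$. The proof rests on an expansion of positivity that does not distinguish between the two regimes, and on a weak Harnack inequality for supersolutions. We also obtain matching upper and lower bounds for fundamental solutions at all distances. They contain the Gaussian and the Barenblatt profiles as special cases.
\end{abstract}

\keywords{Degenerate/singular parabolic equations; Orlicz growth; Harnack inequality; Fundamental solution}

\maketitle

\section{Introduction}

In this paper we identify the growth conditions of Orlicz type under which nonnegative solutions of
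\begin{equation}\label{eq}
\partial_tu-\divergence\A(x,t,u,Du)=0
\end{equation}
satisfy Harnack's inequality, and we find the size of the fundamental solution at every point. The vector field is a Carath\'eodory function subject only to
\begin{equation}\label{structure}
\A(x,t,u,\xi)\cdot\xi\geq\nu\,G(|\xi|),\qquad|\A(x,t,u,\xi)|\leq L\,g(|\xi|).
\end{equation}
Here $0<\nu\leq1\leq L$, $G(s):=sg(s)$, and $g$ is a positive function on $(0,\infty)$ with
\begin{equation}\label{orlicz}
\lambda^{g_0-1}g(s)\leq g(\lambda s)\leq\lambda^{g_1-1}g(s),\qquad s>0,\ \lambda\geq1,
\end{equation}
for some $1<g_0\leq g_1<\infty$. This is the integrated form of Lieberman's condition $g_0-1\leq sg'(s)/g(s)\leq g_1-1$ from \cite{Lieberman}.

A solution of size $k$ in a ball of radius $r$ evolves on the time scale
\[
\theta(k,r):=\frac{k^2}{G(k/r)}=\frac{kr}{g(k/r)}.
\]
The intrinsic Harnack inequality is the estimate
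\begin{equation}\label{harnack}
\frac1c\sup_{B_r(x_0)}u(\cdot,t_0-M\theta)\leq u(x_0,t_0)\leq c\inf_{B_r(x_0)}u(\cdot,t_0+M\theta),\qquad\theta=\theta\big(u(x_0,t_0),r\big),
\end{equation}
with $c$ and $M$ independent of $u$ and $r$. Our main result is that it holds exactly when there are $q>2n/(n+1)$ and $\kappa\in(0,1]$ such that
\begin{equation}\label{S}
G(\lambda s)\geq\kappa\lambda^qG(s),\qquad s>0,\ \lambda\geq1.
\end{equation}
More precisely, \eqref{S} implies \eqref{harnack} for every equation in the class (Theorem~\ref{main}). Conversely, if the second inequality in \eqref{harnack} holds for a single strictly monotone equation in the class, then \eqref{S} holds (Theorem~\ref{necessity}). In particular, Harnack's inequality is true whenever $2n/(n+1)<g_0\leq g_1<\infty$. Under \eqref{S} we also prove a weak Harnack inequality for supersolutions (Theorem~\ref{weakharnack}).

To describe the fundamental solution of mass $m$, assume \eqref{S}, let $R=R(t)$ be the smallest root of $\theta(mR^{-n},R)=t$, and put $h:=mR^{-n}$. Define
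\begin{equation}\label{profile}
\begin{split}
X(k,t)&:=R+\inf_{w>0}\bigg(wt+\int_k^h\frac{ds}{g^{-1}(ws)}\bigg),\qquad0<k\leq h,\\
\Gamma(\rho,t)&:=\sup\big\{k\in(0,h]:X(k,t)\geq\rho\big\},\qquad\sup\emptyset:=0.
\end{split}
\end{equation}
The integral is the distance between the levels $h$ and $k$ in a traveling wave of speed $w$ for the model field $g(|\xi|)\xi/|\xi|$. Theorem~\ref{aronson} states that
\begin{equation}\label{twosided}
c^{-1}\,\Gamma(c|x|,t)\leq u(x,t)\leq c\,\Gamma(|x|/c,t)\qquad\text{in }\R^n\times(0,\infty).
\end{equation}
Consequently, $u(\cdot,t)$ has compact support if $\int_0^1ds/g^{-1}(s)$ converges, and it is positive everywhere otherwise.

For $g(s)=s$ the estimates \eqref{harnack} and \eqref{twosided} are those of Moser \cite{Moser} and Aronson \cite{Aronson}; see also \cite{AS}. For $g(s)=s^{p-1}$ the model equation is treated in \cite{DiBenedetto}. With measurable coefficients, Harnack's inequality is due to DiBenedetto, Gianazza and Vespri, in \cite{DGV1} for $p>2$ and in \cite{DGV2} for $2n/(n+1)<p<2$. It fails for smaller $p$, see \cite{DGV3}. The corresponding weak Harnack inequalities are in \cite{Kuusi} and \cite{GLL}, and bounds for fundamental solutions are in \cite{BRVV} and \cite{RVV}.

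For general $g$, equations that are both degenerate and singular have mostly been studied under regularity assumptions on the vector field, see \cite{BL,OSS,Antonini}. Our starting point is the work of Lindfors \cite{Lindfors}, who solved the obstacle problem for such equations and proved local boundedness with measurable coefficients. He pointed out that even H\"older continuity was open in that generality, and the question is recorded again in \cite{HO}. The cases $g_0\geq2$ and $g_1\leq2$ had been settled in \cite{HL1,HL2}; see also \cite{SV}. Harnack inequalities for double phase and generalized Orlicz equations of degenerate or of singular type appear in \cite{BS,SSY,Skrypnik}. We know of no earlier Harnack inequality for the whole class \eqref{orlicz}, \eqref{S}, and of no counterpart of \eqref{twosided} for general $g$.

The proofs for $p>2$ and $p<2$ differ because positivity behaves in opposite ways. In the first case it lasts but spreads slowly, and in the second it spreads at once but may become extinct. For general $g$ the function $k\mapsto\theta(k,r)$ can oscillate with arbitrarily large amplitude, so both effects occur at different levels of one solution. Our remedy is to follow the level $ke^{-K\tau}$, where $\tau$ is time measured on the scale of that moving level. In these variables the equation gains a positive source of strength $K$. The $\tau$-time needed to turn a bound in measure into a pointwise bound does not depend on $K$, whereas the $\tau$-time for which a bound in measure survives tends to infinity with $K$. One large $K$ therefore works for all $g$.

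Several ingredients are borrowed. For powers and a particular $K$, the change of variables is that of \cite{DGV1,DGV2}. Differential inequalities at successive levels were used in \cite{CD}. The passage from a weak Harnack inequality to the full one follows the plan of \cite{Kuusi}, and comparison with an auxiliary solution appears in \cite{GLL}. The truncation estimates go back to \cite{BG}, the selection of points in Lemma~\ref{meanvalue} is in the spirit of \cite{KS}, and the lower bound in \eqref{twosided} uses a Harnack chain as in \cite{AS}. Converse statements in which Harnack's inequality restricts the underlying space are in \cite{SC,Elenius}. For model equations, integral criteria for finite speed of propagation are classical, see \cite{Kalashnikov}.

Section~\ref{preliminaries} fixes the notation and the rescalings. Section~\ref{basic} contains the energy estimates and the construction of auxiliary solutions. The expansion of positivity (Theorem~\ref{expansion}) is the subject of Section~\ref{positivity}. In Section~\ref{harnacksection} we prove the Harnack inequalities and the necessity of \eqref{S}, and in Section~\ref{fundamental} we treat fundamental solutions.

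\section{Preliminaries}\label{preliminaries}

Throughout, $n\geq2$ and $\Omega_T=\Omega\times(0,T)$ with $\Omega\subset\R^n$ open. We always assume \eqref{orlicz}, and we assume \eqref{S} only where we say so.

\subsection{Notation}

The \emph{data} are $n,g_0,g_1,\nu,L$, together with $q$ and $\kappa$ when \eqref{S} is assumed. Constants depend only on the data unless another dependence is indicated, and the value of $c\geq1$ may change between occurrences. Balls without a specified center are centered at the origin. We write $E\Subset D$ if the closure of $E$ is a compact subset of $D$.

\subsection{Properties of $g$ and $\theta$}

With $g(0):=0$, the function $g$ is an increasing homeomorphism of $[0,\infty)$. The function $G$ is locally Lipschitz, with $G'\leq g_1g$. Separating the cases $b\leq\eps a$ and $b>\eps a$ gives
\begin{equation}\label{young}
g(a)b\leq\eps G(a)+\eps^{1-g_1}G(b),\qquad a,b\geq0,\ 0<\eps\leq1.
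\end{equation}
For $\lambda\geq1$ we have
\begin{equation}\label{theta}
\lambda^{g_0}\leq\frac{\theta(k,\lambda r)}{\theta(k,r)}\leq\lambda^{g_1},\qquad\lambda^{2-g_1}\leq\frac{\theta(\lambda k,r)}{\theta(k,r)}\leq\lambda^{2-g_0}.
\end{equation}
Thus $g$, $g^{-1}$, $G$ and $\theta$ change by bounded factors when their arguments do. We refer to this as \emph{doubling}. Condition \eqref{S} can be written as
\begin{equation}\label{S2}
\theta(\lambda^{-n}k,\lambda r)\geq\kappa\lambda^\beta\theta(k,r),\qquad\lambda\geq1,\quad\beta:=(n+1)q-2n>0.
\end{equation}

\subsection{Orlicz spaces and weak solutions}

The function $G$ is comparable to the Young function $\int_0^sg$, which is doubling together with its complement. Hence the Orlicz space $L^G$ is reflexive, translations are continuous in it and in its dual, and $g(|f|)$ belongs to the dual when $f\in L^G$. Only the values of $\A$ along the solution will matter, so we use the following definition.

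\begin{Definition}
Let $D\subset\R^{n+1}$ be open. Suppose that $u\in L^\infty(I;L^2(B))$ and $u,|Du|\in L^G(B\times I)$ for every cylinder $B\times I\Subset D$. We call $u$ a \emph{supersolution} in $D$ if there is a measurable vector field $\fl$, its \emph{flux}, such that
\begin{equation}\label{flux}
\fl\cdot Du\geq\nu\,G(|Du|),\qquad|\fl|\leq L\,g(|Du|),
\end{equation}
and $\partial_tu-\divergence\fl\geq0$ in the sense of distributions. \emph{Subsolutions} and \emph{solutions} are defined with $\leq$ and $=$ in the last relation.
\end{Definition}

Weak solutions of \eqref{eq} are covered by $\fl=\A(x,t,u,Du)$. The three classes are invariant under addition of constants, a change of sign exchanges sub- and supersolutions, and the positive part of a subsolution is a subsolution.

A \emph{Lebesgue instant} of $u$ is a Lebesgue point of the map $t\mapsto u(\cdot,t)\in L^2_{\rm loc}$. Almost every $t$ is one. For a solution this map has a continuous representative, which we always use, and then every $t$ is a Lebesgue instant. Test functions depending on $u$ are justified between Lebesgue instants by Steklov averaging.

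\subsection{Rescaling}\label{rescaling}

Let $u$ be a supersolution, let $r>0$, and let $k=k(\tau)$ be positive and of class $C^1$. Set
\begin{equation}\label{change}
v(x,\tau):=\frac{u(x_0+rx,t(\tau))}{k(\tau)},\qquad t(\tau):=t_0+\int_0^\tau\theta(k(s),r)\,ds.
\end{equation}
With $\bar\fl:=\fl/g(k/r)$ we obtain
\begin{equation}\label{source}
\partial_\tau v-\divergence\bar\fl\geq-\frac{k'}{k}\,v.
\end{equation}
The pair $v,\bar\fl$ satisfies \eqref{flux} with $g$ replaced by
\begin{equation}\label{family}
g_\tau(s):=\frac{g(\lambda(\tau)s)}{g(\lambda(\tau))},
\end{equation}
where $\lambda=k/r$. We call \eqref{family}, for any positive continuous $\lambda$, a \emph{normalized family}. Each $g_\tau$ satisfies \eqref{orlicz} and $g_\tau(1)=1$. We write $G_\tau$ and $\theta_\tau$ for the associated functions.

For constant $k$ we call \eqref{change} the \emph{$(k,r)$-rescaling}. It preserves sub- and supersolutions as well as \eqref{S}, and it replaces $\theta(l,\rho)$ by $\theta(lk,\rho r)/\theta(k,r)$. It can also be applied when the growth is already given by a normalized family $g_t$. The new time is then defined by $d\tau/dt=1/\theta_t(k,r)$, and the new growth is again a normalized family.

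\section{Basic estimates for solutions}\label{basic}

This section provides an energy inequality and a De Giorgi lemma, both valid for a fixed $g$ with the stated normalizations and for normalized families. We then show that below every nonnegative supersolution there is a solution of prescribed mass, and we estimate how that mass moves.

\begin{Lemma}\label{energy}
Suppose that \eqref{flux} holds and that $\partial_tu-\divergence\fl\geq f$, where $0\leq f\in L^2_{\rm loc}$. Let $\Phi$ be convex and nonincreasing on an interval containing the range of $u$, with $\Phi'$ Lipschitz and piecewise $C^1$, and with $\Phi''>0$ where $\Phi'\neq0$. Let $0\leq\varphi\leq1$ be Lipschitz with compact support in space, and put $\zeta:=\varphi^{g_1+1}$. Then, for Lebesgue instants $t_1<t_2$,
\begin{multline*}
\int\Phi(u)\zeta\dx\bigg|_{t_1}^{t_2}+\frac\nu2\int_{t_1}^{t_2}\!\!\int\Phi''(u)G(|Du|)\zeta\dx\dt\\
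\leq\int_{t_1}^{t_2}\!\!\int\bigg[c\,\Phi''(u)\,G\bigg(\frac{|\Phi'(u)|}{\Phi''(u)}|D\varphi|\bigg)\varphi+\Phi(u)\partial_t\zeta+\Phi'(u)f\zeta\bigg]\dx\dt.
\end{multline*}
The first term in the brackets is read as zero where $\Phi'(u)=0$.
\end{Lemma}

\begin{proof}
Test with $-\Phi'(u)\zeta$. The term containing $D\varphi$ is bounded by
\[
(g_1+1)L\,\Phi''(u)\,\varphi^{g_1}g(|Du|)\,b,\qquad b:=|\Phi'(u)||D\varphi|/\Phi''(u).
\]
Now apply \eqref{young} with $\eps=\nu\varphi/(2(g_1+1)L)$.
\end{proof}

\begin{Lemma}\label{degiorgi}
There is $\delta_0\in(0,|B_1|)$ with the following property. Let $0<T\leq1$, and let $v\leq2$ be a subsolution in $Q:=B_1\times(-T,0)$ for a normalized family, with $|Q\cap\{v>0\}|\leq\delta_0$.
\begin{enumerate}[(i)]
\item If $T=1$, then $v\leq1/4$ almost everywhere in $B_{1/2}\times(-1/2,0)$.
\item If $v$ is continuous in $\overline Q$ and $v(\cdot,-T)\leq0$, then $v\leq1/4$ in $B_{1/2}\times(-T,0)$.
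\end{enumerate}
\end{Lemma}

\begin{proof}
Put $l_j:=(1-2^{-j})/4$ and $\rho_j:=(1+2^{-j})/2$. Let $Q_j:=B_{\rho_j}\times(-\rho_j,0)$ in case (i) and $Q_j:=B_{\rho_j}\times(-T,0)$ in case (ii). Take the usual cutoff functions $\varphi_j$ for $Q_{j+1}\subset Q_j$, with derivatives bounded by $c2^j$ and independent of time in case (ii). Set
\[
A_j:=|Q_j\cap\{v>l_j\}|,\qquad f_j:=(v-l_j)_+^2\varphi_j^{g_1+1}.
\]
We apply Lemma~\ref{energy} to $-v$ with $\Phi(s)=(-s-l_j)_+^2$. Since $s\leq1+G_t(s)$ and $G_t(s)\leq1+s^{g_1}$, this gives
\[
\esssup_t\int f_j\dx+\iint|Df_j|\dx\dt\leq c\,2^{jg_1}A_j.
\]
H\"older's inequality and the Sobolev inequality in $W^{1,1}_0$ yield
\[
\iint f_j^{1+1/n}\dx\dt\leq c\bigg(\esssup_t\int f_j\dx\bigg)^{1/n}\iint|Df_j|\dx\dt.
\]
As $f_j\geq4^{-j-3}$ in $Q_{j+1}\cap\{v>l_{j+1}\}$, we get $A_{j+1}\leq c^{j+1}A_j^{1+1/n}$. Hence $A_j\to0$ if $A_0$ is small enough.
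\end{proof}

\subsection{Auxiliary solutions}

Let $\B(x,t,\xi)$ be a Carath\'eodory field that satisfies \eqref{structure} and is strictly monotone in $\xi$. Let $B$ be a ball and $v_0\in L^2(B)$. Then the Cauchy--Dirichlet problem
\begin{equation}\label{CD}
\partial_tv=\divergence\B(x,t,Dv)\ \text{ in }B\times(t_0,t_1),\qquad v(\cdot,t)\in W_0^{1,G}(B),\qquad v(\cdot,t_0)=v_0
\end{equation}
has a weak solution $v\in C([t_0,t_1];L^2(B))$ with $|Dv|\in L^G(B\times(t_0,t_1))$, see \cite{EM}. We only use bounded $v_0\geq0$. Testing with nondecreasing Lipschitz functions of $v$ that vanish at zero shows that $0\leq v\leq\sup v_0$ and that
\begin{equation}\label{contraction}
t\mapsto\int_B(v(x,t)-l)_+\dx\quad\text{is nonincreasing for every }l\geq0.
\end{equation}
The test function $\min\{v,l\}$ gives
\begin{equation}\label{truncation}
\nu\iint_{\{v\leq l\}}G(|Dv|)\dx\dt\leq l\int_Bv_0\dx.
\end{equation}

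Although $\A$ need not be monotone, a given supersolution can always be compared with solutions of this kind.

\begin{Lemma}\label{comparison}
Let $u\geq0$ be a supersolution in $\Omega_T$, let $B\times(t_0,t_1)\Subset\Omega_T$, and let $t_0$ be a Lebesgue instant. There is a strictly monotone field $\B$, satisfying \eqref{structure} with constants that depend only on the data, such that the solution of \eqref{CD} satisfies $v\leq u$ almost everywhere whenever $0\leq v_0\leq u(\cdot,t_0)$.
\end{Lemma}

\begin{proof}
Put $\B_0(\xi):=\frac\nu2g(|\xi|)\xi/|\xi|$ and $b:=\fl-\B_0(Du)$. Then $b\cdot Du\geq\frac\nu2G(|Du|)$ and $|b|\leq2Lg(|Du|)$. With $\psi(s):=\min\{1,(2s-1)_+\}$ define
\[
\B(x,t,\xi):=\B_0(\xi)+\psi\Big(\frac{b\cdot\xi}{b\cdot Du}\Big)b,
\]
omitting the last term where $Du=0$. That term is monotone in $\xi$, and its scalar product with $\xi$ is nonnegative. It vanishes unless $|\xi|\geq\nu|Du|/(8L)$, so it is bounded by $cg(|\xi|)$. Thus $\B$ is strictly monotone and has the required structure. Moreover, $\B(x,t,Du)=\fl$.

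Since $u\geq0$, the function $(v-u)_+$ has zero lateral boundary values. Testing the inequality for $v-u$ with it and using monotonicity, we get $\int_B(v-u)_+^2\dx\leq0$ for almost every $t$.
\end{proof}

\begin{Lemma}\label{mass}
Assume $g(1)=1$. Let $v$ solve \eqref{CD} in $B_\rho\times(0,T)$, where $\rho\geq2$, with a bounded $v_0\geq0$ that vanishes outside $B_1$ and has integral one.
\begin{enumerate}[(i)]
\item For every $\eps>0$ there is $\delta(\eps)>0$ such that $\int_{B_2}v(x,t)\dx\geq1-\eps$ for $t\leq\delta(\eps)$.
\item Put $\delta_1:=\delta(1/2)$. If \eqref{S} holds and $T\geq\delta_1$, then
\[
|B_2\cap\{v(\cdot,\delta_1)\geq\alpha\}|\geq\alpha|B_2|
\]
for some $\alpha\in(0,1)$ depending only on the data.
\end{enumerate}
\end{Lemma}

\begin{proof}
Fix $l>0$ and let $f:=\min\{(v-l/2)_+,l/2\}$. By \eqref{contraction}, the set $\{f(\cdot,t)>0\}$ has measure at most $2/l$. The Sobolev inequality, applied to $G(l^{1/n}f)\in W_0^{1,1}(B_\rho)$, therefore gives
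\[
\int G(l^{1/n}f)\dx\leq c\,l^{-1/n}\int\big|D\big(G(l^{1/n}f)\big)\big|\dx\leq c\int g(l^{1/n}f)|Df|\dx.
\]
By \eqref{young}, the left side is at most $c\int G(|Df|)\dx$. Integrating in time and using \eqref{truncation}, we find
\begin{equation}\label{levelset}
|\{(x,t):v>l\}|\leq\frac{c\,l}{G(l^{1+1/n})}.
\end{equation}
For $s>0$ take $l=s^{n/(n+1)}$ in \eqref{truncation} and \eqref{levelset}. It follows that $|\{|Dv|>s\}|\leq cs^{n/(n+1)}/G(s)$. Summing over the levels $2^is$, we obtain
\[
\iint_{\{|Dv|>s\}}g(|Dv|)\dx\dt\leq c\,s^{-1/(n+1)}.
\]
Now test the equation with $\min\{1,(2-|x|)_+\}$. For $s\geq1$ we get
\[
\int_{B_2}v(x,t)\dx\geq1-c\,s^{-1/(n+1)}-c\,s^{g_1-1}t.
\]
Choosing first $s$ and then $\delta(\eps)$ proves (i).

For $l\geq1$, \eqref{contraction}, \eqref{levelset} and \eqref{S} give
\[
\delta_1\int(v(x,\delta_1)-l)_+\dx\leq\int_l^\infty|\{v>s\}|\,ds\leq c\,l^{-\beta/n}.
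\]
Fix $l$ so that the right side is at most $\delta_1/4$. By (i), $\int_{B_2}\min\{v(x,\delta_1),l\}\dx\geq1/4$, and (ii) follows.
\end{proof}

\section{Expansion of positivity}\label{positivity}

Here we turn a lower bound on part of a ball into a lower bound on the whole ball at a later time. Condition \eqref{S} is not needed for this. We first assume that the information is available at all times.

\begin{Lemma}\label{shrinking}
For $a\in(0,1)$ there are $\Lambda,\eta_0>0$, depending only on $a$ and the data, with the following property. Let $T>\Lambda$, and let $v\geq0$ be a supersolution in $B_4\times(0,T)$ for a normalized family. If
\[
|B_2\cap\{v(\cdot,t)\geq a\}|\geq a\qquad\text{for almost every }t\in(0,T),
\]
then $v\geq\eta_0$ almost everywhere in $B_1\times(\Lambda,T)$.
\end{Lemma}

\begin{proof}
Let $\varphi:=\min\{1,(3-|x|)_+\}$, $d\mu:=\varphi^{g_1+1}dx$, $\sigma:=\delta_0/8$ and $k_j:=2^{-j}a$. Define
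\[
Y_j(t):=\int\Big(1-\frac{v}{k_j}\Big)_+^2d\mu,\qquad E_j(t):=\int_{\{v<k_j\}}\frac{G_t(|Dv|)}{G_t(k_j)}\,d\mu.
\]
Then $0\leq Y_j\leq|B_3|$. For Lebesgue instants $t'<t''$, Lemma~\ref{energy} gives
\begin{equation}\label{ode}
Y_j(t'')-Y_j(t')\leq\int_{t'}^{t''}F_j\dt,\qquad F_j:=\frac{G_t(k_j)}{k_j^2}\,(c_0-\nu E_j),
\end{equation}
with $c_0$ depending only on the data. We claim that there is $\delta=\delta(a)\in(0,\sigma/4)$ such that, for $j\geq1$ and almost every $t$,
\begin{equation}\label{claim}
Y_j(t)>2\sigma\ \text{ and }\ Y_{j-1}(t)-Y_j(t)\leq\delta\quad\Longrightarrow\quad F_j(t)\leq-k_j^{g_1}.
\end{equation}

Let $S:=\{k_j/2<v(\cdot,t)<k_j\}$. Since $(1-s/2)^2-(1-s)^2\geq1/4$ for $1/2<s<1$, the assumptions in \eqref{claim} give $\mu(S)\leq4\delta$. Consequently $\mu(\{v\leq k_j/2\})\geq2\sigma-4\delta\geq\sigma$. The ball $B':=\{\varphi^{g_1+1}>\sigma/(2|B_3|)\}$ contains $B_2$, so
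\[
|B'\cap\{v\leq k_j/2\}|\geq\sigma/2,\qquad|B'\cap\{v\geq k_j\}|\geq a.
\]
Apply the $L^1$ Poincar\'e inequality in $B'$ to $v$ truncated at these two levels. It yields $\int_S|Dv|\,d\mu\geq\eps_1k_j$ with $\eps_1=\eps_1(a)>0$. For $\lambda\geq1$ and $s\geq0$ we have $s\leq\lambda+\lambda^{1-g_0}G_t(k_js)/G_t(k_j)$. Taking $s=|Dv|/k_j$ and integrating over $S$, we get
\[
\eps_1\leq4\lambda\delta+\lambda^{1-g_0}E_j(t).
\]
Choose $\lambda$ with $\nu\lambda^{g_0-1}\eps_1\geq2(c_0+1)$, and then $\delta\leq\eps_1/(8\lambda)$. Then $\nu E_j(t)\geq c_0+1$. As $G_t(k_j)/k_j^2\geq k_j^{g_1}$, this proves \eqref{claim}.

Put $y_j:=\max\{2\sigma,|B_3|-j\delta\}$, $t_0:=0$ and $t_j:=t_{j-1}+|B_3|k_j^{-g_1}$. We show by induction that $Y_j\leq y_j$ almost everywhere in $(t_j,T)$. This is clear for $j=0$. Suppose it holds for $j-1$, and let $t''>t_{j-1}$ be a Lebesgue instant with $Y_j(t'')>y_j$. By \eqref{ode}, the absolutely continuous function
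\[
Z(t):=Y_j(t'')-\int_t^{t''}F_j(s)\,ds
\]
satisfies $Z\leq Y_j$ almost everywhere in $(t_{j-1},t'')$. Since $y_{j-1}-y_j\leq\delta$, \eqref{claim} shows that $Z'\leq-k_j^{g_1}$ almost everywhere on the part of this interval where $Z>y_j$. Thus, as $t$ decreases from $t''$, the function $Z$ stays above $y_j$ and grows at least at the rate $k_j^{g_1}$. As $Z\leq|B_3|$, we conclude that $t''\leq t_j$. This completes the induction.

Take the first $J$ with $y_J=2\sigma$, and let $l:=k_J/2$. Then
\[
|B_2\cap\{v(\cdot,t)<l\}|\leq8\sigma=\delta_0\qquad\text{for almost every }t\in(t_J,T).
\]
Let $\bar v$ be the $(l,2)$-rescaling of $v$. Lemma~\ref{degiorgi}(i) applies to $1-\bar v$ in every unit cylinder that corresponds to times in $(t_J,T)$. Since $\theta_t(l,2)\leq2l(2/l)^{g_1-1}$, the assertion follows with $\eta_0:=3l/4$ and $\Lambda:=t_J+2l(2/l)^{g_1-1}$.
\end{proof}

The number $\Lambda$ is large, and at a fixed level the hypothesis of the lemma need not persist for so long. It does persist at a rapidly decreasing level.

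\begin{Theorem}\label{expansion}
For $\alpha\in(0,1)$ there are $\eta\in(0,1)$, depending only on $\alpha$ and the data, and a continuous function $\Theta(k,r)$, determined by $\alpha$, the data and $g$, such that
\[
\eta\,\theta(k,r)\leq\Theta(k,r)\leq\eta^{-1}\theta(k,r)
\]
and the following holds. Put $t_1:=t_0+\Theta(k,r)$. Let $u\geq0$ be a supersolution in an open set containing $B_{4r}(x_0)\times[t_0,t_1)$, and let $t_0$ be a Lebesgue instant with
\[
|B_r(x_0)\cap\{u(\cdot,t_0)\geq k\}|\geq\alpha|B_r|.
\]
Then $u\geq\eta k$ almost everywhere in $B_r(x_0)\times(t_1-\eta\theta(k,r),t_1)$.
\end{Theorem}

\begin{proof}
By adding an arbitrarily small constant we may assume $\inf u>0$. Let
\[
\gamma:=\tfrac12\min\{1,g_0-1\},\qquad\Psi(s):=\int_0^s(y^{-\gamma}-1)_+\,dy,\qquad z:=\tfrac14\alpha|B_1|\Psi(1).
\]
Choose $a\in(0,1)$ with $\Psi(a)|B_2|\leq z$ and $a\Psi(1)\leq z$. Let $\Lambda$ and $\eta_0$ be the corresponding constants of Lemma~\ref{shrinking}.

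For a number $K>0$ to be chosen, define $v$ by \eqref{change} with $k(\tau)=ke^{-K\tau}$, and put
\[
\Theta(k,r):=\int_0^{\Lambda+1}\theta(ke^{-Ks},r)\,ds.
\]
By \eqref{source}, $\partial_\tau v-\divergence\bar\fl\geq Kv$ in a neighborhood of $B_4\times[0,\Lambda+1)$. We apply Lemma~\ref{energy} with $\Phi=-\Psi$ and $\varphi=\min\{1,(2-|x|)_+\}$. For $0<s<1$,
\[
\Phi''(s)=\gamma s^{-1-\gamma},\qquad\frac{|\Phi'(s)|}{\Phi''(s)}=\frac{s(1-s^\gamma)}{\gamma},\qquad G_\tau(s)\leq s^{g_0}.
\]
Hence, for almost every $\tau\in(0,\Lambda+1)$,
\begin{equation}\label{persistence}
\int_{B_2}\Psi(v(x,\tau))\dx\geq4z+\int_0^\tau\!\!\int_{B_2\cap\{v<1\}}\big(KP(v,\varphi)-N(v,\varphi)\big)\dx\,d\tau',
\end{equation}
where
\[
P(s,y):=s^{1-\gamma}(1-s^\gamma)\,y^{g_1+1},\qquad N(s,y):=c\,s^{g_0-1-\gamma}(1-s^\gamma)^{g_0}\,y.
\]
These two functions depend only on the data, and in particular not on $K$. They are continuous and nonnegative on $[0,1]^2$, and $N$ vanishes wherever $P$ does. By compactness we can fix $K$, depending only on $\alpha$ and the data, such that
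\[
N\leq KP+\frac{2z}{(\Lambda+1)|B_2|}\qquad\text{on }[0,1]^2.
\]
The right side of \eqref{persistence} is then at least $2z$. By the choice of $a$,
\[
|B_2\cap\{v(\cdot,\tau)\geq a\}|\geq z/\Psi(1)\geq a\qquad\text{for almost every }\tau\in(0,\Lambda+1).
\]
Since $v$ is a supersolution for a normalized family, Lemma~\ref{shrinking} gives $v\geq\eta_0$ in $B_1\times(\Lambda,\Lambda+1)$. This means that
\[
u\geq\eta_0e^{-K(\Lambda+1)}k\qquad\text{almost everywhere in }B_r(x_0)\times(t(\Lambda),t_1).
\]
By doubling, both $\Theta(k,r)$ and $t_1-t(\Lambda)$ are comparable to $\theta(k,r)$.
\end{proof}

Pointwise values of solutions are now justified in the usual way.

\begin{Corollary}\label{continuity}
Locally bounded solutions have locally H\"older continuous representatives, and locally uniformly bounded families of solutions are locally equicontinuous. If \eqref{S} holds, every solution is locally bounded.
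\end{Corollary}

\begin{proof}
Write $Q(\omega,r):=B_r(x_0)\times(t_0-\theta(\omega,r),t_0)$, and suppose that $b\leq u\leq b+\omega$ in this cylinder. Take $\eta$ and $\Theta$ for $\alpha=1/2$. By \eqref{theta} there is $\sigma\in(0,1/4)$, depending only on the data, with $\Theta(\omega/2,\sigma r)<\theta(\omega,r)$. At time $t_0-\Theta(\omega/2,\sigma r)$, one of $u-b$ and $b+\omega-u$ is at least $\omega/2$ on half of $B_{\sigma r}(x_0)$. Theorem~\ref{expansion} and \eqref{theta} give
\[
\essosc_{Q(\omega',\sigma'r)}u\leq\omega':=(1-\eta/2)\omega
\]
for some $\sigma'\in(0,\sigma)$ depending only on the data. On iteration the oscillation decays geometrically, while the radii and the heights of the cylinders decay at most geometrically. This proves the first two assertions.

By \cite[Theorem 4.2 and Corollary 4.4]{Lindfors}, weak solutions for Carath\'eodory fields satisfying \eqref{structure} are locally bounded if $g$ is $C^1$ and $g_0>2n/(n+2)$. The proof of Lemma~\ref{comparison} represents every flux by such a field. Under \eqref{S}, set
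\[
g^*(s):=\sup_{\lambda\geq1}\lambda^{q-1}g(s/\lambda),\qquad\tilde g(s):=\int_1^2g^*(\lambda s)\,d\lambda.
\]
Then $\tilde g\in C^1(0,\infty)$ is comparable to $g$ and satisfies \eqref{orlicz} with $q$ in place of $g_0$. Hence the quoted result applies.
\end{proof}

\section{Harnack's inequality}\label{harnacksection}

We now prove the main result. A lower bound for supersolutions and an upper bound for subsolutions are both expressed in terms of mass, and together they give \eqref{harnack}.

\begin{Theorem}[Weak Harnack inequality]\label{weakharnack}
Assume \eqref{S}. There is a constant $c$, depending only on the data, with the following property. Let $u\geq0$ be a supersolution in $\Omega_T$, and let $t_0$ be a Lebesgue instant with
\[
\frac1{|B_r|}\int_{B_r(x_0)}u(x,t_0)\dx\geq k>0.
\]
Put $\theta:=\theta(k,r)$. If $M>c$ and $B_{cM^{1/\beta}r}(x_0)\times(t_0,t_0+M\theta)\Subset\Omega_T$, then
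\[
u\geq c^{-1}M^{-n/\beta}k\qquad\text{almost everywhere in }B_{2r}(x_0)\times(t_0+c\theta,t_0+M\theta).
\]
\end{Theorem}

\begin{proof}
Translate $(x_0,t_0)$ to the origin and let $m:=k|B_r|/2$. Choose a bounded function $0\leq v_0\leq u(\cdot,0)$ that vanishes outside $B_r$ and has integral $m$. Let $v\leq u$ be the solution given by Lemma~\ref{comparison} in $B_{cM^{1/\beta}r}\times(0,M\theta)$. For the structure constants of $\B$, take $\delta_1$ and $\alpha$ from Lemma~\ref{mass}, and then $\eta$ and $\Theta$ from Theorem~\ref{expansion}. For $\rho\geq r$ set
\[
k_\rho:=m\rho^{-n},\qquad S(\rho):=\delta_1\theta(k_\rho,\rho)+\Theta(\alpha k_\rho,2\rho).
\]
The function $S$ is continuous and comparable to $\theta(k_\rho,\rho)$. By doubling and \eqref{S2},
\[
S(r)\leq c_1\theta,\qquad S(\rho)\geq c_1^{-1}(\rho/r)^\beta\theta.
\]
Thus every $t\in[c_1\theta,M\theta]$ equals $S(\rho)$ for some $\rho$ with $r\leq\rho\leq(c_1M)^{1/\beta}r$. If $c$ is large, $v$ is defined in $B_{8\rho}\times(0,t)$.

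Lemma~\ref{mass}(ii), applied to the $(k_\rho,\rho)$-rescaling of $v$, gives
\[
\big|B_{2\rho}\cap\big\{v(\cdot,\delta_1\theta(k_\rho,\rho))\geq\alpha k_\rho\big\}\big|\geq\alpha|B_{2\rho}|.
\]
By Theorem~\ref{expansion},
\[
v\geq\eta\alpha k_\rho\geq c^{-1}M^{-n/\beta}k\qquad\text{in }B_{2\rho}\times((1-\eta')t,t),
\]
where $\eta'>0$ depends only on the data. As $t$ varies, these intervals cover $(c_1\theta,M\theta)$.
\end{proof}

For $g(s)=s^{p-1}$ we have $\beta=n(p-2)+p$, and the powers of $M$ are those of the Barenblatt solution. Next comes the estimate for subsolutions.

\begin{Lemma}\label{meanvalue}
Assume \eqref{S}, and put $\theta:=\theta(k,r)$. Let $u\geq0$ be a continuous subsolution in a neighborhood of $\overline{B_r(x_0)}\times I$. There are $\delta_2\in(0,1)$ and $c$, depending only on the data, such that:
\begin{enumerate}[(i)]
\item if $I=[t_0-\theta,t_0]$ and $\int_{B_r(x_0)}u(x,t)\dx\leq\delta_2kr^n$ for all $t\in I$, then $u(x_0,t_0)<k$;
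\item if $I=[t_0-\theta/2,t_0]$ and $\int_{B_r(x_0)}u(x,t)\dx\leq kr^n$ for all $t\in I$, then $u(x_0,t_0)\leq ck$.
\end{enumerate}
\end{Lemma}

\begin{proof}
After rescaling, $k=r=\theta=1$. Let $k_j:=2^j$, $r_j:=\eps2^{-j/n}$ and $\theta_j:=\theta(k_j,r_j)$. By \eqref{theta} and \eqref{S2}, $\theta_j\leq\eps\kappa^{-1}2^{-j\beta/n}$. Fix $\eps\in(0,1)$ so that $\sum r_j<1$ and $\sum\theta_j<1$.

Suppose that $u(x_0,t_0)\geq1$. Given a point with $u(x_j,t_j)\geq k_j$, let $Q_j:=B_{r_j}(x_j)\times(t_j-\theta_j,t_j)$. If $\sup_{Q_j}u>2k_j$, choose $(x_{j+1},t_{j+1})\in Q_j$ at which $u\geq k_{j+1}$. All these cylinders lie in $B_1(x_0)\times I$, where $u$ is bounded, so the process stops at some $j$. Then $u\leq2k_j$ in $Q_j$.

Let $\bar u$ be the $(k_j,r_j)$-rescaling of $u$ at $(x_j,t_j)$. The subsolution $\bar u-1/2$ is at least $1/2$ at the origin, so the conclusion of Lemma~\ref{degiorgi}(i) fails for it. Therefore $|Q_j\cap\{u>k_j/2\}|>\delta_0r_j^n\theta_j$. At some time $t\in I$ we then have
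\[
\int_{B_1(x_0)}u(x,t)\dx>\tfrac12\delta_0k_jr_j^n=\tfrac12\delta_0\eps^n.
\]
This proves (i) for any $\delta_2\leq\delta_0\eps^n/2$.

For (ii), apply (i) with level $\lambda^nk/\delta_2$ and radius $r/\lambda$. By \eqref{S2} and doubling, we can fix $\lambda\geq1$ so that $\theta(\lambda^nk/\delta_2,r/\lambda)\leq\theta/2$.
\end{proof}

The forward estimate will be used at levels below the value of the solution, so we state it in that form.

\begin{Proposition}\label{forward}
Assume \eqref{S}. There is $M_1>1$, and for each $M\geq M_1$ a constant $c=c(M)$, with the following property. Let $u\geq0$ be a solution in $\Omega_T$, let $u(x_0,t_0)\geq k>0$, and put $\theta:=\theta(k,r)$. If $B_{cr}(x_0)\times(t_0-\theta,t_0+M\theta)\Subset\Omega_T$, then
\[
u(\cdot,t_0+M\theta)\geq k/c\qquad\text{in }\overline{B_r(x_0)}.
\]
\end{Proposition}

\begin{proof}
The solution is continuous by Corollary~\ref{continuity}. By Lemma~\ref{meanvalue}(i), there is $t'\in[t_0-\theta,t_0]$ at which its average over $B_r(x_0)$ is at least $k':=\delta_2k/|B_1|$. By doubling, $\theta':=\theta(k',r)$ lies in $[\theta/c_1,c_1\theta]$. Define $M'$ by $t'+M'\theta'=t_0+M\theta$, so that
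\[
M/c_1\leq M'\leq c_1(M+1).
\]
If $M_1$ is large enough, Theorem~\ref{weakharnack} applies with $k'$, $t'$ and $M'$. The claim follows by continuity.
\end{proof}

\begin{Theorem}[Harnack inequality]\label{main}
Assume \eqref{S}. There are $M,c\geq1$, depending only on $n,g_0,g_1,\nu,L,q,\kappa$, with the following property. Let $u\geq0$ be a solution in $\Omega_T$, let $u(x_0,t_0)>0$, and put $\theta:=\theta(u(x_0,t_0),r)$. If
\[
B_{cr}(x_0)\times(t_0-2M\theta,t_0+2M\theta)\Subset\Omega_T,
\]
then
\[
\frac1c\sup_{B_r(x_0)}u(\cdot,t_0-M\theta)\leq u(x_0,t_0)\leq c\inf_{B_r(x_0)}u(\cdot,t_0+M\theta).
\]
\end{Theorem}

\begin{proof}
Write $k:=u(x_0,t_0)$. Let $c_1$ be the constant of Proposition~\ref{forward} for $M_1$, and put $l:=2c_1k$. By doubling, $\theta/c_2\leq\theta(l,r)\leq c_2\theta$. We take $M:=c_2M_1$. The second inequality is Proposition~\ref{forward}.

Suppose that $u(y,t_0-M\theta)\geq l$ for some $y\in B_r(x_0)$. By \eqref{theta} there is $\rho\in[r,c_2^2r]$ with $\theta(l,\rho)=c_2\theta$, that is, $M_1\theta(l,\rho)=M\theta$. If $c\geq1+c_1c_2^2$, we may apply Proposition~\ref{forward} at $(y,t_0-M\theta)$ with $l$, $\rho$ and $M_1$. It gives $u(x_0,t_0)\geq l/c_1=2k$, which is impossible. This proves the first inequality.
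\end{proof}

\subsection{Necessity of the growth condition}

The converse needs only the forward estimate, and only for one equation. That equation may be the model one, with $\A(\xi)=g(|\xi|)\xi/|\xi|$.

\begin{Theorem}\label{necessity}
Let $\A(x,t,\xi)$ be defined for $(x,t)\in\R^n\times(0,\infty)$, satisfy \eqref{structure}, and be strictly monotone in $\xi$. Suppose that there are $M>0$ and $c_0>\max\{1,M\}$ such that every bounded, continuous, nonnegative weak solution of this equation, in any cylinder $\Omega_T$, satisfies the second inequality in \eqref{harnack} with $c=c_0$ whenever $u(x_0,t_0)>0$ and
\[
B_{c_0r}(x_0)\times(t_0-c_0\theta,t_0+c_0\theta)\Subset\Omega_T.
\]
Then \eqref{S} holds, with $q$ and $\kappa$ depending only on $n,g_0,g_1,\nu,L,M,c_0$.
\end{Theorem}

\begin{proof}
In this proof constants may also depend on $M$ and $c_0$. Fix $s>0$. The $(s,1)$-rescaling at the origin preserves the hypothesis and reduces matters to $g(1)=1$. Put
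\[
b:=1+\frac{M}{2c_0},\qquad t_j:=b^j\delta_1,\qquad k_j:=\frac{c_0^{-j}}{2|B_2|},
\]
and define $r_j$ and $\rho_j$ by
\[
\theta(k_j,r_j)=\frac{t_j}{2c_0},\qquad k_j|B_{\rho_j}|=2.
\]
Fix an integer $J$. Let $v$ solve \eqref{CD} for $\A$ in $B_\rho\times(0,2t_J)$, with $v_0=\chi_{B_1}/|B_1|$ and $\rho>2+\sum_{j=0}^J(\rho_j+c_0r_j)$. It is bounded, hence continuous by Corollary~\ref{continuity}, and $\int v(x,t)\dx\leq1$. Lemma~\ref{mass}(i), which does not use \eqref{S}, provides $x_0\in B_2$ with $v(x_0,t_0)\geq k_0$.

Suppose that $j\leq J$, $|x_j|\leq2+\sum_{i<j}\rho_i$ and $v(x_j,t_j)\geq k_j$. Because of the bound on the mass, $v(\cdot,t_j)$ takes a value below $k_j$ in $B_{\rho_j}(x_j)$. This ball therefore contains a point $x_{j+1}$ with $v(x_{j+1},t_j)=k_j$. Since $t_j+M\theta(k_j,r_j)=t_{j+1}$, the hypothesis gives
\[
v(\cdot,t_{j+1})\geq k_{j+1}\qquad\text{in }B_{r_j}(x_{j+1}).
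\]
This continues the construction. It also shows that $k_{j+1}|B_{r_j}|\leq1$, whence $r_j\leq ck_j^{-1/n}$ and
\[
b^j\delta_1=2c_0\,\theta(k_j,r_j)\leq c\,\theta(k_j,k_j^{-1/n}).
\]
As $J$ was arbitrary, this holds for all $j$. With $\eps:=\log b/\log c_0>0$, doubling gives
\[
\frac{k^2}{G(k^{1+1/n})}=\theta(k,k^{-1/n})\geq c^{-1}k^{-\eps},\qquad0<k\leq1.
\]
Undoing the rescaling and writing $\lambda=k^{-(n+1)/n}$, we obtain
\[
G(s/\lambda)\leq c\lambda^{-q}G(s),\qquad q:=\frac{(2+\eps)n}{n+1}.
\]
The constants do not depend on $s$, so this is \eqref{S}.
\end{proof}

\section{Fundamental solutions}\label{fundamental}

In this last section we assume \eqref{S} and prove \eqref{twosided}. By \eqref{S2}, the continuous function $R\mapsto\theta(mR^{-n},R)$ tends to zero at zero and to infinity at infinity. Hence the quantities in \eqref{profile} are well defined.

\begin{Definition}
A \emph{fundamental solution} of mass $m>0$ is a solution $u\geq0$ in $\R^n\times(0,\infty)$ with $\int_{\R^n}u(x,t)\dx\leq m$ for all $t$, and such that, as $t\to0$,
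\[
\int_{B_r}u(x,t)\dx\to m\ \text{ for every }r>0,\qquad u(\cdot,t)\to0\ \text{ locally uniformly in }\R^n\setminus\{0\}.
\]
\end{Definition}

\begin{Proposition}
If $\A=\A(x,t,\xi)$ is defined on $\R^n\times(0,\infty)$ and is strictly monotone in $\xi$, then \eqref{eq} has a fundamental solution of every mass.
\end{Proposition}

\begin{proof}
Let $v_i$ solve \eqref{CD} in $B_i\times(0,i)$ with initial value $m\chi_{B_{1/i}}/|B_{1/i}|$, and extend it and its flux $\fl_i$ by zero to negative times. Near any compact subset of $\R^{n+1}\setminus\{0\}$ it is a solution for large $i$. Its mass is at most $m$, so Lemma~\ref{meanvalue}(ii) with small $r$ and $k=mr^{-n}$ bounds it there independently of $i$.

By Corollary~\ref{continuity}, a subsequence converges locally uniformly in $\R^{n+1}\setminus\{0\}$ to a function $u$ that vanishes for $t\leq0$. By Lemma~\ref{energy}, we may also assume that $Dv_i\rightharpoonup Du$ locally in $L^G$ and $\fl_i\rightharpoonup\fl$ locally in the dual space. Then $\partial_tu=\divergence\fl$ for $t>0$. Let $\varphi\in C_c^\infty(\R^n\times(0,\infty))$. Testing the two equations with $v_i\varphi$ and $u\varphi$ and using the uniform convergence, we get
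\[
\iint\varphi\,\fl_i\cdot Dv_i\dx\dt\to\iint\varphi\,\fl\cdot Du\dx\dt.
\]
Minty's argument gives $\fl=\A(x,t,Du)$.

The bound on the mass follows from Fatou's lemma. Finally, the rescaled Lemma~\ref{mass}(i) passes to the limit. It gives $\int_{B_{2r}}u(x,t)\dx\geq(1-\eps)m$ for $0<t\leq\delta(\eps)\theta(mr^{-n},r)$.
\end{proof}

The bounds themselves require no monotonicity.

\begin{Theorem}\label{aronson}
There is a constant $c$, depending only on the data, such that every fundamental solution of mass $m$ satisfies
\[
c^{-1}\,\Gamma(c|x|,t)\leq u(x,t)\leq c\,\Gamma(|x|/c,t)
\]
for all $x\in\R^n$ and $t>0$, where $\Gamma$ is defined in \eqref{profile}.
\end{Theorem}

\begin{proof}
Fix $t$. The $(h,R)$-rescaling replaces $X(k,t)$ by $X(hk,t)/R$. We may therefore assume that $t=m=h=R=1$ and $g(1)=1$. Lemma~\ref{meanvalue}(ii) gives $u(\cdot,1)\leq c$. By the definition of $\Gamma$, it remains to show for $0<k\leq1$ that
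\begin{align}
u(x,1)&\geq k/c\quad\text{if }|x|\leq X(k,1)/c,\label{lower}\\
u(x,1)&\leq ck\quad\text{if }|x|\geq cX(k,1).\label{upper}
\end{align}
Let $\varrho(l,w):=l/g^{-1}(wl)$. This function is doubling in both variables and decreasing in $w$, and
\begin{equation}\label{wave}
\theta(l,\varrho(l,w))=\frac{\varrho(l,w)}{w},\qquad X(k,1)=1+\inf_{w>0}\bigg(w+\int_k^1\varrho(s,w)\frac{ds}s\bigg).
\end{equation}

{\bf Lower bound.} By \eqref{S2}, we can fix $r>0$, depending only on the data, such that $k_r:=1/(2|B_r|)$ satisfies $c\,\theta(k_r,r)\leq1/4$, where $c$ is the constant of Theorem~\ref{weakharnack}. For some $t_0\in(0,1/4)$ the average of $u(\cdot,t_0)$ over $B_r$ is at least $k_r$. That theorem, with $M=1/\theta(k_r,r)$, gives
\[
u(\cdot,1/2)\geq1/c_1\qquad\text{in }\overline{B_r}.
\]

Let $c_2\geq2$ be the constant of Proposition~\ref{forward} for $M_1$, and let $J\geq1$ be the smallest integer with $c_2^{-J}\leq k$. Put $l_j:=c_1^{-1}c_2^{-j}$ and $r_j:=\varrho(l_j,w)$, where $w>0$ is chosen so that
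\[
M_1\sum_{j=0}^{J-1}\theta(l_j,r_j)=\frac{M_1}{w}\sum_{j=0}^{J-1}r_j=\frac12.
\]
Such a $w$ exists because the middle expression decreases continuously from infinity to zero. Each $\theta(l_j,r_j)$ is less than $1/2$. We can thus apply Proposition~\ref{forward} $J$ times, starting at time $1/2$, and we obtain
\[
u(x,1)\geq l_J\geq\frac{k}{c_1c_2}\qquad\text{for }|x|\leq r+\sum_{j=0}^{J-1}r_j.
\]
The last sum equals $w/(2M_1)$. By doubling, it is also at least $c^{-1}\int_k^1\varrho(s,w)\,ds/s$. Now \eqref{lower} follows from \eqref{wave}.

{\bf Upper bound.} Since $u(\cdot,1)\leq c$, we may assume $k\leq1/2$. Fix $\eps>0$ and $w>0$. Let $U:=(u-\eps)_+$ for $t>0$ and $U:=0$ for $t\leq0$. This function vanishes near each point $(x,0)$ with $x\neq0$, so it is a continuous subsolution in $\{x\neq0\}$. By Lemma~\ref{meanvalue}(ii),
\begin{equation}\label{top}
U(x,t)\leq c_3\qquad\text{for }|x|\geq2\text{ and all }t.
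\end{equation}

This time let $l_j:=c_32^{-j}$, and let $J\geq1$ be the smallest integer with $2^{-J}\leq k$. Define
\[
r_j:=\varrho(l_j,w)\ \text{ for }1\leq j\leq J,\qquad r_j:=\max\{\varrho(l_j,w),r_J\}\ \text{ for }j>J.
\]
Then $\inf_jr_j>0$, and $r_{j+1}\leq c_4r_j$ by doubling. Since $\theta(l,r)/r$ increases with $r$, \eqref{wave} gives $\theta(l_j,r_j)\geq r_j/w$. Put
\[
\delta:=\frac{\delta_0}{|B_1|},\qquad d_j:=\frac{\delta r_j}{w},\qquad W:=\frac{(1+c_4)w}{\delta},\qquad X_j:=2+\sum_{i=1}^jr_i.
\]
For $j\geq0$, call the triple $(x,t,j)$ \emph{bad} if
\[
t>0,\qquad|x|\geq X_j+Wt,\qquad U(x,t)>l_j.
\]
We claim that there are no bad triples.

Suppose that $(x,t,j)$ is bad. Then $j\geq1$ by \eqref{top}, and $Q:=B_{r_j}(x)\times(t-d_j,t)$ lies in $\{|y|\geq2\}$. The $(l_j,r_j)$-rescaling turns $Q$ into a cylinder of measure at most $\delta_0$. Suppose we had $U\leq2l_j$ in $Q$ and $U\leq l_j/2$ on its base. Then Lemma~\ref{degiorgi}(ii), applied to the rescaled function minus $1/2$, would give $U(x,t)\leq3l_j/4$. Hence one of the following occurs.
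\begin{enumerate}[(a)]
\item There is $(y,s)\in Q$ with $U(y,s)>l_{j-1}$. Then $0<s<t$ and $|y|\geq X_{j-1}+Ws$, so $(y,s,j-1)$ is bad.
\item There is $y\in\overline{B_{r_j}(x)}$ with $U(y,t-d_j)>l_{j+1}$. Then $t-d_j>0$. Since $Wd_j\geq r_j+r_{j+1}$, we have $|y|\geq X_{j+1}+W(t-d_j)$, so $(y,t-d_j,j+1)$ is bad.
\end{enumerate}
Repeating this, we obtain an infinite sequence of bad triples with decreasing positive times. A step of type (b) lowers the time by at least $\inf_jd_j>0$, so there are only finitely many such steps. After the last one, each step lowers $j$ by one, which cannot go on forever. This proves the claim.

Taking $j=J$ and $t=1$ and letting $\eps\to0$, we conclude that $u(x,1)\leq c_3k$ for $|x|\geq X_J+W$. By doubling and $k\leq1/2$,
\[
X_J+W\leq c\bigg(1+w+\int_k^1\varrho(s,w)\frac{ds}s\bigg).
\]
Since $w$ was arbitrary, \eqref{upper} follows from \eqref{wave}.
\end{proof}

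\begin{Corollary}
Let $u$ be a fundamental solution and let $t>0$. If
\[
\int_0^1\frac{ds}{g^{-1}(s)}<\infty,
\]
then the support of $u(\cdot,t)$ lies between two balls centered at the origin, with radii comparable to $\lim_{k\to0}X(k,t)<\infty$. If the integral diverges, then $u(\cdot,t)>0$ in $\R^n$.
\end{Corollary}

\begin{proof}
The function $\Gamma(\rho,t)$ is positive for $\rho<\lim_{k\to0}X(k,t)$ and vanishes for larger $\rho$. If the integral converges, the choice $w=1$ in \eqref{profile} shows that the limit is finite. If it diverges, then for every $w_0>0$
\[
X(k,t)\geq\min\bigg\{w_0t,\int_k^h\frac{ds}{g^{-1}(w_0s)}\bigg\},
\]
so the limit is infinite.
\end{proof}

\begin{Remark}
For $g(s)=s$ one finds
\[
\Gamma(\rho,t)=mt^{-n/2}\exp\big(-(\rho-\sqrt t)_+^2/(4t)\big).
\]
For $g(s)=s^{p-1}$ with $p>2$, the function $X(k,t)$ is comparable to $R(t)$ for all $k$. For $2n/(n+1)<p<2$, the profile $\Gamma(\rho,t)$ is comparable to $\min\{h,(t/\rho^p)^{1/(2-p)}\}$.

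Other growth functions give new types of decay. Let $g(s)=s/\log^a(e+1/s)$ with $a\geq0$, and fix $m$ and $t$. If $a<1$, then $\log(1/u)$ is comparable to $|x|^{2/(1-a)}$ for large $|x|$. If $a=1$, then $\log\log(1/u)$ is comparable to $|x|^2$ for large $|x|$. If $a>1$, the support is compact.
\end{Remark}

\end{document}
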